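\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{times}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{introthm}{Theorem}
\newtheorem{introcor}[introthm]{Corollary}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{question}[equation]{Question}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\Z}{{\bf Z}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\R}{{\bf R}}
\newcommand{\C}{{\bf C}}
\newcommand{\U}{{\rm U}}
\newcommand{\SU}{{\rm SU}}
\newcommand{\rD}{{\rm D}}
\newcommand{\e}{{\rm e}}
\newcommand{\CS}{{\rm CS}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\IN}{{\rm I}^N_*}
\newcommand{\IIN}{{\mathbb I}^N_*}
\newcommand{\Nnd}{{\mathcal N_{N,d}}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cX}{{\mathcal X}}
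\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Hol}{Hol}
\DeclareMathOperator{\grad}{grad}

\title{\large\bf Mapping Class Groups and Symplectic Isotopies\\ of Moduli Spaces of Higher Rank Bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A finite extension of the mapping class group of a closed surface acts by symplectomorphisms on the moduli space of stable bundles of rank $N$ with a fixed determinant of degree coprime to $N$. For $N=2$, Dostoglou and Salamon asked whether this action is faithful up to symplectic isotopy. Smith proved that it is in genus two, and Daemi and Scaduto in every genus at least two. In this paper, faithfulness is proved for every rank and every coprime degree. We also treat the singular moduli spaces of non-coprime degree and the character varieties of all compact simply connected Lie groups. The main tool is $\U(N)$-instanton Floer homology, which we control using the polynomial invariants of algebraic surfaces.
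\end{abstract}

\tableofcontents

\section{Introduction}

Moduli spaces of flat connections on a closed surface carry a natural symplectic form \cite{AB,Go}, and each orientation preserving diffeomorphism of the surface induces a symplectomorphism. It is hard to tell these maps apart by topological means. For example, the generators found by Atiyah and Bott show that the Torelli group acts trivially on the rational cohomology of the moduli space of stable bundles of coprime rank and degree. In rank two, a finer tool is provided by instanton Floer homology, whose relation to this action goes back to Dostoglou and Salamon \cite{DoSa1,DoSa2}.

Polynomial invariants and instanton Floer homology also exist in higher rank \cite{Kr,Cu,KM:YAFT}. Daemi and Xie \cite{DX} obtained information about the Floer homology of the product of a circle and a surface from the invariants of closed algebraic surfaces, by way of a non-degenerate pairing on that Floer group. Their aim was a rank three invariant of sutured manifolds. Here we use the same pairing, in every rank, to decide which mapping classes become symplectically trivial.

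\subsection{Motivation}

Let $\Sigma$ be a closed connected surface of genus $g\geq 2$. Let $\Sigma^\circ$ be the complement of the interior of a closed disc $U\subset\Sigma$, let $\pi$ be the fundamental group of $\Sigma^\circ$ based at a boundary point, and let $\partial\in\pi$ be the boundary loop. For a compact connected simply connected Lie group $G\neq 1$ and an element $z$ of its center $Z(G)$, define:
\[
 \cM(G,z):=\{\rho\in\Hom(\pi,G)\mid \rho(\partial)=z\}/G.
\]
This is the space of flat connections on a principal $G/Z(G)$-bundle $P_z$ over $\Sigma$, modulo the identity component of the gauge group. It is acted on by the group $\Gamma(G,z)$ of isotopy classes of automorphisms of $P_z$ which cover orientation preserving diffeomorphisms. This group is a finite extension of the mapping class group:
\[
 1\to H^1(\Sigma;Z(G))\to\Gamma(G,z)\to\Mod(\Sigma)\to 1.
\]
For $G=\SU(N)$ and $z=\zeta^d$, where $\zeta=\e^{2\pi i/N}$, we write $\Nnd$ and $\Gamma_{N,d}$. If $d$ is coprime to $N$, then $\Nnd$ is a closed simply connected symplectic manifold. It is the Fano variety of stable bundles of rank $N$ with a fixed determinant of degree $d$ \cite{NS,AB}.

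\begin{question}\label{q:main}
Suppose $d$ is coprime to $N$. Is the homomorphism $\Gamma_{N,d}\to\pi_0\Symp(\Nnd)$ injective?
\end{question}

For $N=2$ this is the question of Dostoglou and Salamon \cite{DoSa1}. Smith answered it positively for $g=2$ \cite{Sm:quadrics}. Daemi and Scaduto did so for all $g\geq2$ \cite{DS1}, using a version of the Atiyah--Floer conjecture and a strategy of Clarkson \cite{Cl}. In \cite{DS2} they replaced the Atiyah--Floer conjecture with holonomy perturbations, as proposed by Mrowka. They also extended their theorem there to traceless $\SU(2)$-representations of punctured surfaces, where earlier results are due to Seidel \cite{Se} and to Wehrheim and Woodward. We know of no answer to Question \ref{q:main} in the literature for any $N\geq3$.

Two steps in \cite{DS2} are tied to low rank. One is the approximation of Hamiltonian isotopies by holonomy perturbations, which is carried out for $\SU(2)$. The other is the non-vanishing of Floer homology for irreducible 3-manifolds. This is due to Kronheimer and Mrowka for $N=2$ \cite{KM:P,KM:suture}, and to Daemi, Iida and Scaduto for $N=3$ \cite{DIS}. The proofs in \cite{KM:suture,DIS} need eigenvalue computations that rest on explicit relations in the cohomology ring of $\Nnd$.

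\subsection{Statement of Results}

Our first theorem answers Question \ref{q:main}.

\begin{introthm}\label{thm:faithful}
Suppose $g\geq2$, $N\geq2$, and $d$ is coprime to $N$. Then the homomorphism
\[
 \Gamma_{N,d}\to\pi_0\Symp(\Nnd)
\]
is injective. Moreover, no non-trivial element of $\Gamma_{N,d}$ acts on $\Nnd$ as a uniform limit of Hamiltonian diffeomorphisms.
\end{introthm}

In the remaining cases $\cM(G,z)$ is a singular space. Smooth conjugation invariant functions on $\Hom(\pi,G)$ still define Hamiltonian flows on it. These flows generate a group $\Ham(\cM(G,z))$ of {\it Hamiltonian homeomorphisms} (Definition \ref{def:ham}).

\begin{introthm}\label{thm:singular}
Suppose $g\geq 2$. Suppose also that either $G=\SU(N)$ and $z$ is arbitrary, or $G$ is arbitrary and $z=1$. If an element of $\Gamma(G,z)$ acts on $\cM(G,z)$ as a uniform limit of Hamiltonian homeomorphisms, then its image in $\Mod(\Sigma)$ is central. That is, the image is trivial, or $g=2$ and it is the hyperelliptic involution.
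\end{introthm}

The exception does occur, since the hyperelliptic involution acts trivially on $\cM(\SU(2),1)$ in genus two. A related question about $\SU(2)$ character varieties was proposed by Lipshitz; see \cite[Section 4]{DS1}.

Both theorems come from an intersection property. For an oriented simple closed curve $c\subset\Sigma^\circ$ and $u\in G$, define the compact set:
\[
 \cL_c^u:=\{[\rho]\in\cM(G,z)\mid \rho(c)\text{ is conjugate to }u\}.
\]

\begin{introthm}\label{thm:intersect}
Let $c,c'\subset\Sigma^\circ$ be non-separating simple closed curves. Suppose that isotopies in $\Sigma$ can neither make them disjoint nor move them into a common one-holed torus. Then for all $N\geq2$, all $d$, all central $u,u'\in\SU(N)$ and all $\psi\in\Ham(\Nnd)$:
\[
 \psi(\cL_c^u)\cap\cL_{c'}^{u'}\neq\emptyset.
\]
\end{introthm}

Theorem \ref{thm:faithful} has the following consequence in algebraic geometry. It covers curves which acquire only separating nodes, where the Jacobians do not degenerate.

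\begin{introcor}\label{cor:degenerate}
Consider a holomorphic family of stable curves of genus $g\geq2$ over a disc $\Delta$, whose only singular fiber is the central one. Over $\Delta\setminus\{0\}$, fix a line bundle on the family whose fiber degree is coprime to $N\geq 2$. Then the associated family of moduli spaces of stable rank $N$ bundles with this determinant does not extend to a smooth projective family over $\Delta$, even after a finite base change.
\end{introcor}

The plan of the proof follows \cite{DS1,DS2}. From $c$ and $c'$ we build an irreducible 3-manifold, and we show that a failure of Theorem \ref{thm:intersect} would make its Floer homology vanish. The two steps mentioned above are handled as follows.

For the first step we perturb the Chern-Simons functional slice by slice, in the manner of \cite{DoSa2}. This realizes the flow of any smooth invariant function exactly, in any rank and degree. Earlier realizations of Hamiltonian flows by $\SU(2)$ holonomy perturbations are in \cite{HK,Ze,DS2}.

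For the second step we use the results of \cite{DX} and compute no eigenvalues. The 3-manifold lies in a Lefschetz fibration, and we embed the complement of a fiber in an algebraic surface. Non-vanishing for that surface shows that the relative invariant of the complement is non-zero. The pairing of Daemi and Xie then allows us to put the fiber back.

\subsection{Outline of Contents}

Section \ref{sec:background} defines Hamiltonian homeomorphisms and recalls what we need about $\U(N)$-instantons. Section \ref{sec:nonvan} supplies the non-vanishing statement in arbitrary rank. The results stated above are proved in Section \ref{sec:action}. One analytical proposition, which concerns large perturbations, is stated in Section \ref{sec:background} and proved in Section \ref{sec:large}. Section \ref{sec:questions} lists some questions.

Manifolds are understood to be smooth and oriented. We often use one symbol for a cycle, its homology class and the Poincar\'e dual class.

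\section{Character Varieties and Higher Rank Bundles}\label{sec:background}

\subsection{Hamiltonian Flows}\label{sub:flows}

Fix an invariant inner product on the Lie algebra $\mathfrak g$ of $G$. A {\it system of annuli} is a collection of immersions
\[
 q_1,\dots,q_{2g}:S^1\times[-1,1]\to{\rm int}(\Sigma^\circ)
\]
which agree on a neighborhood of $\{1\}\times[-1,1]$, and whose core loops form a free basis of the fundamental group of $\Sigma^\circ$. Every free basis is represented by such a system. The core loops identify $\Hom(\pi,G)$ with $G^{2g}$, once the base points are joined by a path.

Let $h:G^{2g}\to\R$ be a smooth function which is invariant under simultaneous conjugation. Let $\beta\geq0$ be a bump function on $(-1,1)$ with integral $1$. For a connection $A$ on the trivial $G$-bundle over $\Sigma^\circ$, define:
\begin{equation}\label{eq:H}
 H(A):=\int_{-1}^1h\big(\Hol_{q_1(\cdot,x)}A,\dots,\Hol_{q_{2g}(\cdot,x)}A\big)\,\beta(x)\,dx.
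\end{equation}
This function is gauge invariant. If $A$ is flat with holonomy $\rho_A$, then $H(A)=h(\rho_A)$. Since the $q_i$ are immersions, the derivative of $H$ has the form
\begin{equation}\label{eq:X}
 dH_A(a)=\int_{\Sigma^\circ}\langle\cX(A)\wedge a\rangle
\end{equation}
for a smooth $\mathfrak g$-valued 1-form $\cX(A)$ supported in the annuli. Gauge invariance of $H$ implies that $\cX$ is gauge equivariant and that $d_A\cX(A)=0$.

\begin{lemma}\label{lem:V}
There is a smooth $G$-equivariant vector field $V$ on $\Hom(\pi,G)$, tangent to the level sets of $\rho\mapsto\rho(\partial)$, with the following property. If $A_s$ is a path of flat connections on $\Sigma^\circ$ and $\frac{d}{ds}A_s=\lambda(s)\cX(A_s)$, then $\frac{d}{ds}\rho_{A_s}=\lambda(s)V(\rho_{A_s})$.
\end{lemma}

\begin{proof}
Given $\rho$, choose a flat connection $A$ with $\rho_A=\rho$. Let $V(\rho)$ be the derivative of the based holonomy at $A$ in the direction of the $d_A$-closed form $\cX(A)$. Two choices of $A$ differ by a based gauge transformation, so $V(\rho)$ is well defined. Equivariance under constant gauge transformations gives $G$-equivariance. Locally $A$ can be chosen to depend smoothly on $\rho$, so $V$ is smooth. The form $\cX(A)$ vanishes near the boundary, and hence $V$ preserves $\rho(\partial)$. The last assertion holds by construction.
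\end{proof}

The flow of $V$ therefore descends to $\cM(G,z)$. On the smooth locus the symplectic form is $\omega(a,b)=\int\langle a\wedge b\rangle$. Thus \eqref{eq:X} says that this flow is the Hamiltonian flow of $h$ there, as studied by Goldman \cite{Go}.

\begin{definition}\label{def:ham}
The group $\Ham(\cM(G,z))$ is generated by the time one maps of these flows, for all systems of annuli and all $h$ and $\beta$. The subgroup $K(G,z)\subset\Gamma(G,z)$ consists of the elements whose action lies in the closure of $\Ham(\cM(G,z))$ in the homeomorphism group of $\cM(G,z)$, with the uniform topology.
\end{definition}

Suppose $d$ is coprime to $N$. Then $\{\rho\mid\rho(\partial)=\zeta^d\}$ is a closed submanifold of $\SU(N)^{2g}$ on which ${\rm PU}(N)$ acts freely, so every smooth function on $\Nnd$ comes from some $h$. Any Hamiltonian diffeomorphism is a uniform limit of products of time one maps of autonomous Hamiltonians. Hence the group in Definition \ref{def:ham} has the same closure as the usual group of Hamiltonian diffeomorphisms.

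Each element of $\Gamma(G,z)$ acts by a map of the form:
\begin{equation}\label{eq:action}
 [\rho]\mapsto[\eta\cdot(\rho\circ\phi_*^{-1})].
\end{equation}
Here $\eta\in\Hom(\pi,Z(G))$, and $\phi$ is a diffeomorphism which fixes $U$ pointwise and represents the image of the element in $\Mod(\Sigma)$. The subgroup $H^1(\Sigma;Z(G))$ acts by the maps with $\phi={\rm id}$.

\begin{lemma}\label{lem:normal}
The subgroup $K(G,z)$ is normal in $\Gamma(G,z)$.
\end{lemma}

\begin{proof}
A diffeomorphism $\phi$ carries a system of annuli to another one, and conjugates the corresponding flows. Multiplication by $\eta$ is realized by twisting connections with a flat $Z(G)$-bundle. It conjugates the flow of $h$ to the flow of $\rho\mapsto h(\eta^{-1}\rho)$. So the maps \eqref{eq:action} normalize $\Ham(\cM(G,z))$, and hence also its closure.
\end{proof}

\begin{lemma}\label{lem:restrict}
Suppose the identity component $G'$ of the centralizer of a subgroup $J\subset G$ is isomorphic to $\SU(n)$. Let $\iota:\cM(G',1)\to\cM(G,1)$ be the natural map. For every $\psi\in\Ham(\cM(G,1))$ there is $\psi'\in\Ham(\cM(G',1))$ with $\psi\circ\iota=\iota\circ\psi'$.
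\end{lemma}

\begin{proof}
It suffices to treat the flow of a single function $h$. A $G'$-connection $A$ is fixed by the constant gauge transformations with values in $J$. By equivariance $\cX(A)$ is fixed too, so it takes values in the Lie algebra of $G'$. By \eqref{eq:X} it agrees with the form defined by the restrictions to $G'$ of $h$ and of the inner product. Thus $V$ restricts to the vector field of $h|_{(G')^{2g}}$ on $\Hom(\pi,G')$. Rescaling the inner product of $G'$ has the same effect as rescaling this function.
\end{proof}

\subsection{Polynomial Invariants and Floer Homologies}

Fix $N\geq2$. For a connected manifold $X$, let $\A(X)$ be the free graded commutative algebra over $\C$ on classes $\alpha_{(r)}$, depending linearly on $\alpha$, where $2\leq r\leq N$ and $\alpha\in H_i(X)$ with $i\leq2$. A closed 4-manifold $X$ with $b^+(X)\geq2$ and a 2-cycle $w$ determine the $\U(N)$-polynomial invariant
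\[
 \rD_{X,w}:\A(X)\to\C.
\]
Up to sign, it depends only on the class of $w$ modulo $N$ \cite[Subsection 2.1]{DX}. Signs will play no role. For a tuple $\Lambda=(\Lambda^2,\dots,\Lambda^N)$ of surfaces and $\xi\in\A(X)$, write:
\[
 \rD_{X,w}(\xi\e^{\Lambda}):=\sum_{m_2,\dots,m_N\geq0}\rD_{X,w}\Big(\xi\prod_r(\Lambda^r_{(r)})^{m_r}\Big)\prod_r\frac{t_r^{m_r}}{m_r!}\in\C[\![t_2,\dots,t_N]\!].
\]
A single surface in the exponent stands for the tuple with all entries equal to it.

The following is the higher rank form of a theorem of Donaldson \cite{Do:inv}.

\begin{theorem}[{\cite[Subsection 2.3]{DX}}]\label{thm:alg}
Let $S$ be a smooth complex projective surface with $p_g(S)>0$, and let $\ell$ be a very ample class. Suppose $w$ represents the first Chern class of a holomorphic line bundle, and its intersection number with some surface is coprime to $N$. Then $\rD_{S,w}(\ell_{(2)}^m)\neq0$ for all large $m$ in a certain residue class modulo $2N$.
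\end{theorem}

A pair $(Y,\gamma)$ of a closed connected 3-manifold and an embedded 1-cycle is {\it $N$-admissible} if $\gamma\cdot R$ is coprime to $N$ for some closed surface $R\subset Y$. The cycle determines a $\U(N)$-bundle with first Chern class $\gamma$. We fix a connection on its determinant which is trivial outside a thin neighborhood of $\gamma$, and consider connections with this determinant. The Chern-Simons functional $\CS$, after a small perturbation, defines the Floer homology $\IN(Y,\gamma)$ with complex coefficients \cite{KM:YAFT}.

Given a tuple $L=(l_2,\dots,l_N)$ of classes in $H_1(Y)$, Daemi and Xie define the Fukaya-Floer homology $\IIN(Y,\gamma,L)$. It is a module over a ring which contains $\C[\![t_2,\dots,t_N]\!]$.

\begin{theorem}[{\cite[Subsections 3.3 and 6.3]{DX}}]\label{thm:FF}
Fukaya-Floer homology has the following properties.
\begin{itemize}
\item[(i)] It is the inverse limit of the homology groups of complexes $\mathfrak C_j\otimes R_j$. Here $\mathfrak C_j$ is a Floer complex of $(Y,\gamma)$, and $R_j$ is a finite dimensional local algebra. Modulo the maximal ideal of $R_j$, the differential is the Floer differential.
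\item[(ii)] Let $X=X_1\cup_YX_2$ be closed with $b^+(X)\geq2$. Let $w=w_1\cup w_2$ meet $Y$ in $\gamma$, let the surfaces $\Lambda=\Lambda_1\cup\Lambda_2$ meet $Y$ in $L$, and let $\xi_k\in\A(X_k)$. The first piece determines an element $\rD_{X_1,w_1}(\xi_1\e^{\Lambda_1})$ of $\IIN(Y,\gamma,L)$, the second determines a linear functional $\rD^{X_2,w_2}(\xi_2\e^{\Lambda_2})$, and:
\[
 \rD_{X,w}(\xi_1\xi_2\e^{\Lambda})=\rD^{X_2,w_2}(\xi_2\e^{\Lambda_2})\circ\rD_{X_1,w_1}(\xi_1\e^{\Lambda_1}).
\]
\item[(iii)] Let $F$ be a closed connected surface of positive genus and $x\in F$. Let $Y=S^1\times F$ and $\gamma=S^1\times\{x\}$, let every $l_r$ equal $[\gamma]$, and put $\delta=D^2\times\{x\}$. For each non-zero $q\in\IIN(Y,\gamma,L)$, there are $\xi\in\A(F)$ and $i\in\Z$ such that:
\[
 \rD^{D^2\times F,\,\delta+iF}(\xi\e^{\delta})(q)\neq0.
\]
\end{itemize}
\end{theorem}

Part (iii) is the non-degeneracy mentioned in the introduction.

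\subsection{Holonomy Perturbations}

We recall the perturbations of \cite[Subsection 3.2]{KM:YAFT}. Take immersions $S^1\times D^2\to Y$, finitely many, say $k$, which agree near $\{1\}\times D^2$. Take also a smooth conjugation invariant function on $\U(N)^k$, and a non-negative 2-form with integral $1$ supported in the interior of $D^2$. For each point of $D^2$, evaluate the function on the holonomies of a connection around the $k$ loops through that point. Integrating the result against the 2-form gives a {\it cylinder function}.

\begin{prop}\label{prop:large}
Suppose $(Y,\gamma)$ is $N$-admissible and $f$ is a finite sum of cylinder functions, not necessarily small. If $\CS+f$ has no critical points, then $\IN(Y,\gamma)=0$.
\end{prop}

This principle is familiar for $N=2$ \cite{KM:Dehn,Ze}. The proof is given in Section \ref{sec:large}.

\section{Algebraic Surfaces and Non-vanishing}\label{sec:nonvan}

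The purpose of this section is Proposition \ref{prop:irreducible}, which is an input for Theorem \ref{thm:intersect}. For $N=2$ and $N=3$ it can be quoted from \cite{KM:suture} and \cite{DIS}. The passage from 3-manifolds to symplectic 4-manifolds is that of \cite{KM:P}. Lefschetz fibrations were used to prove non-vanishing of 4-manifold invariants in \cite{OS,Si,DIS}. The idea of enlarging a Lefschetz fibration to a holomorphic one appears, in genus two, in \cite{Au}.

\subsection{Lefschetz Fibrations over the Disc}

Throughout this subsection, $W\to D^2$ is a Lefschetz fibration whose fiber $F$ is closed and connected of genus $n\geq3$, and whose vanishing cycles are non-separating. Fix a base point in $D^2$ and a distinguished system of vanishing paths, with vanishing cycles $v_1,\dots,v_m$.

\begin{lemma}\label{lem:section}
Every class $w\in H^2(W;\Z)$ with $w[F]=1$ is Poincar\'e dual to a section.
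\end{lemma}

\begin{proof}
A point of $F$ which misses the vanishing cycles gives a section $\sigma$, and $w-\sigma$ restricts to zero on $F$. The space $W$ deformation retracts onto the union of $F$ and the $m$ thimbles. So $w-\sigma$ comes from $H^2(W,F)$, which has a basis dual to the thimbles.

Let $\tau_i\subset D^2$ be a properly embedded arc which crosses the $i$-th vanishing path once and misses the others. Trivialize the fibration over a strip around $\tau_i$ so that $\sigma$ is constant there. Since $v_i$ is non-separating, there is a based loop $a_i$ in the fiber with $a_i\cdot v_i=1$. The relative cycle $a_i\times\tau_i$ misses $F$, meets the $i$-th thimble algebraically once, and misses the other thimbles. Hence $w-\sigma$ is an integral combination of these cycles. Changing $\sigma$ so that it runs through a power of $a_i$ across the strip adds any prescribed multiple of $a_i\times\tau_i$ to its class.
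\end{proof}

\begin{lemma}\label{lem:branched}
Let $\iota$ be an orientation preserving immersion of a closed disc into a compact Riemann surface $B$, and let $D'$ be a concentric smaller disc. Then there are a compact connected Riemann surface $B'$ containing $D'$, and a holomorphic map $B'\to B$ which restricts to $\iota$ on $D'$ and is unbranched there.
\end{lemma}

\begin{proof}
After shrinking the disc slightly and perturbing its boundary, we may assume that the image of the boundary has only transverse double points. Triangulate $B$ so that this image lies in the 1-skeleton, and lift the triangulation to the disc. Add disjoint copies of triangles of $B$ until all triangles of $B$ have the same number of lifts.

Consider an edge of $B$, with adjacent triangles $T$ and $T'$. Each interior edge of the disc above it joins a lift of $T$ to a lift of $T'$. So the lifts of $T$ and of $T'$ have equally many free sides above this edge, and we glue these sides in pairs. The result is a closed surface which contains the interior of the disc, and which covers $B$ with branching only at vertices. Take the component containing the disc, and pull back the complex structure.
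\end{proof}

\begin{prop}\label{prop:embed}
Let $w\in H^2(W;\Z)$ satisfy $w[F]=1$. There is an orientation preserving embedding of $W$ in a smooth complex projective surface $S$ with the following properties.
\begin{itemize}
\item[(i)] The class $w$ is the restriction of the class $w_S$ of a curve in $S$.
\item[(ii)] Some very ample class $\ell$ restricts to $aw$ on $W$, for a positive integer $a$.
\item[(iii)] If $H_2(W)$ contains a class of positive square, then $p_g(S)>0$.
\end{itemize}
\end{prop}

\begin{proof}
Represent $w$ by a section $\sigma$, which meets $F$ at a point $x$. The vanishing cycles can then be regarded as curves in $F\setminus\{x\}$. Their isotopy classes there determine the pair $(W,\sigma)$ up to diffeomorphism (see \cite[Chapter 8]{GS}).

Let $\mathcal U\subset\overline M_{n,1}$ be the open set of pointed curves which have no non-trivial automorphisms and are either smooth or irreducible with one node. It is a smooth connected quasi-projective variety, and it carries a universal projective family with a section. The nodal curves form a non-empty smooth divisor $\mathcal D$. The preimage of $\mathcal U\setminus\mathcal D$ in Teichm\"uller space is the complement of a proper closed analytic subset, so it is connected. Therefore the monodromy $\pi_1(\mathcal U\setminus\mathcal D)\to\Mod(F,x)$ is onto.

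Let $B^\circ\subset\mathcal U$ be a general linear section of dimension one. By the theorems of Bertini and Lefschetz \cite[Part II]{GM}, it is smooth and connected, it meets $\mathcal D$ transversely in a non-empty set, and $\pi_1(B^\circ\setminus\mathcal D)$ surjects onto $\pi_1(\mathcal U\setminus\mathcal D)$. So the family over $B^\circ$ is a Lefschetz fibration with a section, and its monodromy group is $\Mod(F,x)$. Let $B$ be the smooth completion of $B^\circ$.

Identify the fiber over a point $b\in B^\circ\setminus\mathcal D$ with $(F,x)$. The group $\Mod(F,x)$ acts transitively on non-separating curves. So for each $i$ there is a path in $B^\circ$ from $b$ to $\mathcal D$, meeting $\mathcal D$ only at its end, whose vanishing cycle is $v_i$. Make these paths immersed, and make them leave $b$ in distinct directions in the order of their indices. They may cross themselves and each other. Thickening them gives an orientation preserving immersion of a disc into $B^\circ$, in which only the $m$ end points map to $\mathcal D$. The pullback of the family to this disc has vanishing cycles $v_1,\dots,v_m$, so it is $(W,\sigma)$.

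Extend the immersion to a map $B'\to B$ by Lemma \ref{lem:branched}. Pull the family back to the preimage of $B^\circ$, complete it to a projective surface over $B'$, and resolve the singularities. The completion and the resolution leave the part over the disc unchanged. We obtain a smooth projective surface $S\to B'$ containing $W$, and a holomorphic section $w_S$ extending $\sigma$. This proves (i).

For (ii), let $\ell_0$ be an ample class. On the components $E$ of a reducible fiber, consider the function:
\[
 E\mapsto\frac{\ell_0\cdot E}{\ell_0\cdot F}-w_S\cdot E.
\]
Its linear extension vanishes on the full fiber. The kernel of the intersection form on the components is spanned by the full fiber, so this function is given by intersection with a $\Q$-divisor supported in the fiber. Let $\Theta$ be the sum of these divisors over all reducible fibers. Then $w_S+\Theta$ has positive degree on every component of every fiber, and hence $w_S+\Theta+kF$ is ample for large $k$. Let $\ell$ be a very ample multiple. The fibers in $W$ are irreducible, so $\Theta$ misses $W$, and $F$ can be represented by a fiber outside $W$. This proves (ii).

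A class in $H_2(W)$ is orthogonal to $F$, which is a non-zero class of square zero in $S$. If $b^+(S)=1$, the orthogonal complement of such a class is negative semi-definite. So in the situation of (iii) we have $2p_g(S)+1=b^+(S)>1$.
\end{proof}

\subsection{Replacing the Fiber}

\begin{prop}\label{prop:lefschetz}
Let $X\to S^2$ be a Lefschetz fibration with $b^+(X)\geq2$, with fiber $F$ of genus at least $3$, and with non-separating vanishing cycles. If $w\cdot F=1$, then $\rD_{X,w+iF}\neq0$ for some integer $i$.
\end{prop}

\begin{proof}
Write $X=W\cup(D^2\times F)$. Since $b^+(X)\geq2$, there is a class of positive square orthogonal to $F$, and such a class comes from $H_2(W)$. Apply Proposition \ref{prop:embed} to $w|_W$, and let $W'$ be the closure of $S\setminus W$. The class $\ell-aw_S$ vanishes on $W$, so it is represented by a class $\ell'\in H_2(W')$.

By Theorem \ref{thm:alg}, $\rD_{S,w_S}((aw_S+\ell')_{(2)}^m)\neq0$ for some $m$. Expanding the power, we find $k$ such that:
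\begin{equation}\label{eq:nonzero}
 \rD_{S,w_S}\big((\ell'_{(2)})^k\,\e^{w_S}\big)\neq0.
\end{equation}

The restriction of $w_S$ to $\partial W=S^1\times F$ equals that of $w$. It extends over $D^2\times F$ and has degree one on $F$, so it is dual to $S^1\times\{x\}$. We can therefore represent $w_S$ by a surface $w_1\cup w_2$, with $w_1\subset W$ and $w_2\subset W'$, which meets $\partial W$ in $S^1\times\{x\}$. By \eqref{eq:nonzero} and Theorem \ref{thm:FF}(ii), the element
\[
 q:=\rD_{W,w_1}(\e^{w_1})
\]
is non-zero. It lies in the module of Theorem \ref{thm:FF}(iii). Combining parts (iii) and (ii) of that theorem gives $\xi$ and $i$ such that:
\[
 \rD_{X,\,(w_1\cup\delta)+iF}(\xi\e^{w_1\cup\delta})\neq0.
\]
The classes $w_1\cup\delta$ and $w$ agree on $W$, so they differ by a multiple of $F$.
\end{proof}

\begin{prop}\label{prop:irreducible}
If $(Y,\gamma)$ is $N$-admissible and $Y$ is irreducible, then $\IN(Y,\gamma)\neq0$.
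\end{prop}

\begin{proof}
Admissibility gives $b_1(Y)>0$, so $Y$ has a taut foliation \cite{Ga}. By \cite[Proposition 15]{KM:P}, $Y$ is a separating hypersurface in a closed symplectic manifold $(X_0,\omega)$ such that $H_1(X_0;\Z)=0$, $b^+(X_0)\geq2$, and $H^2(X_0;\Z)\to H^2(Y;\Z)$ is onto. (Gabai's foliation may fail to be smooth along torus leaves. The contact structures used in \cite{KM:P} exist in this case too \cite{Bo,KR}.)

Perturb and rescale $\omega$ so that its class is integral. Let $k$ be a large multiple of $2N$. There is a Lefschetz pencil on $X_0$ with fiber class $k[\omega]$ \cite{Do:pencils}, and its fibers can be taken irreducible \cite[Theorem 3.10]{Sm:pencils}. Their genus is large by the adjunction formula. Move $Y$ off the base points and blow these up. This gives a Lefschetz fibration $X\supset Y$ to which Proposition \ref{prop:lefschetz} applies.

Choose a class on $X_0$ which restricts to $\gamma$ on $Y$. Adding a multiple of an exceptional sphere, we obtain a class $w$ on $X$ with $w|_Y=\gamma$ and $w\cdot F=1$. Then $\rD_{X,w+iF}\neq0$ for some $i$. Put:
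\[
 w':=w+iF-ik[\omega].
\]
Since $N$ divides $k$, we have $\rD_{X,w'}\neq0$. Since $F$ and $k[\omega]$ agree on $Y$, we have $w'|_Y=\gamma$.

We have $H_1(X)=0$, and the symmetric algebra of $H_2(X)$ is spanned by powers of integral classes. So $\rD_{X,w'}(\xi\e^{\Lambda})\neq0$ for some product $\xi$ of point classes and some tuple of surfaces $\Lambda$. By Theorem \ref{thm:FF}(ii), $\IIN(Y,\gamma,L)\neq0$ for $L=\Lambda\cap Y$.

Suppose $\IN(Y,\gamma)=0$. Filter each complex of Theorem \ref{thm:FF}(i) by the powers of the maximal ideal. The filtration is finite, and its quotients are direct sums of copies of the acyclic complex $\mathfrak C_j$. So all these complexes are acyclic and $\IIN(Y,\gamma,L)=0$, which is a contradiction.
\end{proof}

\section{The Action of the Mapping Class Group}\label{sec:action}

\subsection{Pairs of Curves}

Let $c$ and $c'$ be as in Theorem \ref{thm:intersect}. Form a compression body $C_-$ by attaching a 2-handle to $\Sigma\times[-1,0]$ along $c\times\{-1\}$. Form $C_+$ by attaching a 2-handle to $\Sigma\times[1,2]$ along $c'\times\{2\}$. Define:
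\[
 C:=C_-\cup(\Sigma\times[0,1])\cup C_+.
\]
The boundary of $C$ consists of two surfaces of genus $g-1$. Let $Y$ be the double of $C$.

\begin{lemma}\label{lem:irred}
The 3-manifold $Y$ is irreducible.
\end{lemma}

\begin{proof}
An essential curve in $\Sigma$ which bounds a disc in $C_-$ is either isotopic to $c$, or bounds a one-holed torus which contains $c$ after an isotopy \cite[Section 2]{BV}. The same holds for $C_+$ and $c'$.

Suppose that disjoint essential curves $s$ and $s'$ bound discs in $C_-$ and $C_+$, respectively. They are not both non-separating, because $c$ and $c'$ cannot be made disjoint. By symmetry we may assume that $s'$ bounds a one-holed torus $T'$ containing $c'$. We claim that $c$ can be isotoped off $s'$. This is clear if $s$ is isotopic to $c$. Otherwise $s$ bounds a one-holed torus $T$ containing $c$, and the separating curve $s'$ is either disjoint from $T$ or parallel to $\partial T$. This proves the claim. Since $c$ cannot be isotoped off $c'$, it then lies in $T'$, contrary to our assumption.

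So the Heegaard splitting of $C$ into $C_-$ and $C_+$ is strongly irreducible. By the theorems of Haken and of Casson and Gordon \cite{CG}, $C$ is irreducible and has incompressible boundary. Hence its double is irreducible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:intersect}]
We first choose a 1-cycle in $Y$. Outside a thin neighborhood of a 1-cycle, a projectively flat connection on the associated bundle is a flat $\SU(N)$-connection. If it is projectively flat over a disc which meets the cycle algebraically $j$ times, then its holonomy around the boundary of the disc is $\zeta^j$, with a suitable orientation convention.

Let $\gamma_0\subset C$ consist of arcs $\{p\}\times[-1,2]$ with $p\in{\rm int}(U)$, together with parallel copies of the co-cores of the two 2-handles. Choose their numbers and orientations so that this rule assigns $\zeta^d$ to $\partial$, $u$ to $c$ and $u'$ to $c'$. The union of $\gamma_0$ with its mirror image is a closed 1-cycle in $Y$.

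Since $\partial C$ has positive genus, $H^1(C;\Z)\neq0$. So $C$ contains a properly embedded surface, and a loop which meets it algebraically once. Let $R\subset Y$ be the double of this surface. By adding copies of the mirror image of the loop to our 1-cycle, we obtain $\gamma$ with:
\[
 \gamma\cap C=\gamma_0,\hspace{1cm}\gamma\cdot R=1.
\]
Thus $(Y,\gamma)$ is $N$-admissible, whatever the value of $d$.

Write $\psi=\psi_k\circ\dots\circ\psi_1$, where $\psi_j$ is the time one map associated to a function $H_j$ as in \eqref{eq:H}. Let $\cX_j$ be the corresponding 1-form. Choose bump functions $\lambda_1,\dots,\lambda_k\geq0$ with integral $1$, supported in disjoint subintervals of $(0,1)$ arranged from left to right. For a connection $A$ on $Y$, let $A_s$ be its restriction to $\Sigma^\circ\times\{s\}$. The determinant is trivialized there, so $A_s$ is an $\SU(N)$-connection. Define:
\[
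 f(A):=\kappa\sum_{j=1}^k\int_0^1\lambda_j(s)H_j(A_s)\,ds,
\]
where the constant $\kappa\neq0$ is fixed below. Each summand is a cylinder function. Its solid tori are the products of the annuli with an interval in $s$, its 2-form is $\beta(x)\lambda_j(s)\,dx\,ds$, and its invariant function is any smooth invariant extension of $\kappa h_j$ to $\U(N)^{2g}$.

By Lemma \ref{lem:irred} and Proposition \ref{prop:irreducible}, $\IN(Y,\gamma)\neq0$. By Proposition \ref{prop:large}, $\CS+f$ has a critical point $A$. It is projectively flat away from the solid tori, which lie in ${\rm int}(\Sigma^\circ)\times(0,1)$. On $\Sigma^\circ\times[0,1]$, put $A$ in a gauge where it has no $ds$ component. Then:
\[
 F_A=F_{A_s}+ds\wedge\tfrac{d}{ds}A_s.
\]
The derivative of $\CS$ in a direction $a$ is a constant multiple of $\int\langle F_A\wedge a\rangle$. The derivative of $f$ does not involve the $ds$ component of $a$, and it is given by \eqref{eq:X} on each slice. So for the appropriate value of $\kappa$, which depends only on the normalization of $\CS$, the critical point equations become:
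\[
 F_{A_s}=0,\hspace{1cm}\tfrac{d}{ds}A_s=\sum_{j=1}^k\lambda_j(s)\cX_j(A_s).
\]

The connection is projectively flat over $U\times\{s\}$, so $\rho_{A_s}(\partial)=\zeta^d$. Lemma \ref{lem:V} gives $[\rho_{A_1}]=\psi([\rho_{A_0}])$. The connection is also projectively flat over $C_-$ and $C_+$, where $c\times\{0\}$ and $c'\times\{1\}$ bound discs. By the choice of $\gamma_0$, we have $\rho_{A_0}(c)=u$ and $\rho_{A_1}(c')=u'$. Therefore $[\rho_{A_1}]\in\psi(\cL_c^u)\cap\cL_{c'}^{u'}$.
\end{proof}

\subsection{Mapping Classes and Hamiltonian Homeomorphisms}

\begin{lemma}\label{lem:subgroup}
There is a subgroup $J\subset G$ whose centralizer has identity component isomorphic to $\SU(n)$, for some $n\geq2$.
\end{lemma}

\begin{proof}
By including all but one of the simple factors in $J$, we may assume that $G$ is simple. If $G=\SU(n)$, take $J=1$. Otherwise, let $G'\cong\SU(2)$ be the subgroup associated to the highest root. Let $J$ be the connected semisimple subgroup whose roots are those orthogonal to the highest root. It commutes with $G'$. Outside type $A$, the highest root is orthogonal to all simple roots but one, so ${\rm rank}\,J={\rm rank}\,G-1$. As $J$ is semisimple, its centralizer has rank at most one. The identity component of the centralizer is therefore $G'$.
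\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:singular}]
By Lemma \ref{lem:normal}, the image of $K(G,z)$ in $\Mod(\Sigma)$ is a normal subgroup. Suppose it is not central. Then it contains a pseudo-Anosov class $\phi$ \cite{Lo,Iv}. Fix a non-separating curve $c\subset\Sigma^\circ$. After replacing $\phi$ with a power, $c$ and $c':=\phi(c)$ fill $\Sigma$ \cite{MM}. In particular they satisfy the hypothesis of Theorem \ref{thm:intersect}.

Let $\hat\phi\in K(G,z)$ be a lift of $\phi$, acting as in \eqref{eq:action}. Then $\hat\phi(\cL_c^1)=\cL_{c'}^u$ for the central element $u=\eta(c')$. For any $u'\neq u$ in $G$, the compact sets $\cL_{c'}^u$ and $\cL_{c'}^{u'}$ are disjoint. So any $\psi\in\Ham(\cM(G,z))$ which is close enough to $\hat\phi$ satisfies:
\begin{equation}\label{eq:displace}
 \psi(\cL_c^1)\cap\cL_{c'}^{u'}=\emptyset.
\end{equation}

If $G=\SU(N)$, take $u'\neq u$ to be central. Then \eqref{eq:displace} contradicts Theorem \ref{thm:intersect}.

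If $G$ is arbitrary and $z=1$, let $G'\cong\SU(n)$ be given by Lemma \ref{lem:subgroup}, and take $u'\in Z(G')$ different from $u$. Lift $\psi$ to $\psi'\in\Ham(\cM(G',1))$ by Lemma \ref{lem:restrict}. By Theorem \ref{thm:intersect}, the sets $\psi'(\cL_c^1)$ and $\cL_{c'}^{u'}$ have a common point in $\cM(G',1)$. Its image in $\cM(G,1)$ contradicts \eqref{eq:displace}.
\end{proof}

It remains to deal with a finite subgroup in the coprime case. We use a theorem of Albers \cite{Al}: in a closed monotone symplectic manifold, a closed monotone Lagrangian with minimal Maslov number at least two which can be displaced by a Hamiltonian diffeomorphism is null-homologous modulo $2$.

\begin{lemma}\label{lem:finite}
If $d$ is coprime to $N$, then $K(\SU(N),\zeta^d)\cap H^1(\Sigma;\Z/N)$ is trivial.
\end{lemma}

\begin{proof}
Let $\eta\in H^1(\Sigma;\Z/N)$ be non-trivial. Choose standard generators $a_1,b_1,\dots,a_g,b_g$ of $\pi$ with $\partial=\prod[a_i,b_i]$ and $\eta(a_1)\neq1$. Define:
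\[
 L:=\{[\rho]\mid\rho(a_i)=1\text{ for }i<g\},\hspace{.7cm}L':=\{[\rho]\mid\rho(b_i)=1\text{ for }i<g\}.
\]
The pairs in $\SU(N)^2$ with commutator $\zeta^d$ are irreducible and form a single conjugacy class. It follows that $L$ and $L'$ are embedded copies of $\SU(N)^{g-1}$. They are the Lagrangians associated to two compression bodies from $\Sigma$ to a torus \cite{WW}.

They meet in one point. The commutator map is a submersion at an irreducible pair. So near this point the elements $\rho(a_i)$ and $\rho(b_i)$ with $i<g$ give local coordinates on $\Nnd$, in which $L$ and $L'$ are complementary coordinate subspaces. The intersection is thus transverse, and $[L]\neq0$ in $H_*(\Nnd;\Z/2)$.

The manifold $\Nnd$ is monotone and $L$ is simply connected. Hence $L$ is monotone, and its minimal Maslov number is twice the minimal Chern number of $\Nnd$. By the theorem of Albers, $L$ cannot be displaced. On the other hand, $\rho(a_1)=\eta(a_1)\neq1$ on $\eta(L)$, so $\eta(L)\cap L=\emptyset$. Any map close enough to $\eta$ also displaces $L$. Therefore $\eta$ is not a uniform limit of Hamiltonian diffeomorphisms.
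\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:faithful}]
Let $\hat\phi\in K(\SU(N),\zeta^d)$. By Theorem \ref{thm:singular}, its image in $\Mod(\Sigma)$ is trivial or is the hyperelliptic involution in genus two. A uniform limit of Hamiltonian diffeomorphisms is homotopic to the identity, so $\hat\phi$ acts trivially on cohomology. Slant product with the second Chern class of the universal bundle gives an equivariant isomorphism $H_1(\Sigma;\Q)\cong H^3(\Nnd;\Q)$ \cite{NR,AB}. The hyperelliptic involution acts on this space by $-1$. So $\hat\phi\in H^1(\Sigma;\Z/N)$, and $\hat\phi=1$ by Lemma \ref{lem:finite}. This is the second assertion.

Since $\Nnd$ is simply connected, every symplectic isotopy is Hamiltonian. The first assertion follows.
\end{proof}

\subsection{Degenerations}

\begin{proof}[Proof of Corollary \ref{cor:degenerate}]
The hypotheses are preserved by finite base change, so it suffices to treat the given family. Its monodromy in $\Mod(\Sigma)$ is a non-empty product of positive powers of Dehn twists about disjoint essential curves. In particular it is non-trivial. Over $\Delta\setminus\{0\}$, the theorem of Narasimhan and Seshadri \cite{NS} identifies the family of moduli spaces with a bundle with fiber $\Nnd$. The monodromy of this bundle is a lift $\hat\phi\in\Gamma_{N,d}$ of that of the curves, and the form $\omega$ is K\"ahler on each fiber.

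Suppose the family extends to a smooth projective family. A relative projective embedding gives a second family of K\"ahler forms on the fibers. These make the family a symplectic fibration over the whole disc, so their monodromy is trivial in $\pi_0\Symp$. Since $b_2(\Nnd)=1$, the two families of forms are cohomologous after rescaling by a constant. The linear path between them consists of K\"ahler forms. By Moser's theorem, the two symplectic fibrations over a circle around $0$ are isomorphic. Thus $\hat\phi$ is symplectically isotopic to the identity, which contradicts Theorem \ref{thm:faithful}.
\end{proof}

\section{Large Perturbations}\label{sec:large}

We now prove Proposition \ref{prop:large}. The only point needing attention is that $f$ is not small. We use the following properties of a finite sum $f$ of cylinder functions \cite[Subsection 3.2]{KM:YAFT}. The function $f$ is bounded, its gradient is uniformly bounded in $L^\infty$, and the gradient is continuous with respect to the $L^2$ norm on connections.

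\begin{lemma}\label{lem:gap}
If $\CS+f$ has no critical points, then there is $\epsilon>0$ such that $\|\grad(\CS+f)(B)\|_{L^2}\geq\epsilon$ for every connection $B$.
\end{lemma}

\begin{proof}
Otherwise there is a sequence $B_n$ along which the gradient tends to zero in $L^2$. Since $\grad f$ is bounded, the curvatures of the $B_n$ are bounded in $L^2$. By Uhlenbeck's theorem in dimension three, a subsequence converges weakly in $L^2_1$ after gauge transformations, and hence strongly in $L^4$. Let $B$ be the limit. The curvatures converge weakly in $L^2$, and $\grad f(B_n)$ converges to $\grad f(B)$. So $B$ solves the critical point equation, and it is gauge equivalent to a smooth solution by elliptic regularity. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:large}]
Let $f_0$ be a small perturbation which defines the Floer complex $\mathfrak C$ of $(Y,\gamma)$. The critical points of $\CS+f_0$ are finite in number, irreducible and non-degenerate.

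For $T\geq0$, choose functions $\chi_T:\R\to[0,1]$, depending smoothly on $T$ and supported in $[-T-1,T+1]$. We require that $\chi_0=0$, that $\int|\chi_T'|\leq2$, and that $\chi_T=1$ on $[-T,T]$ when $T\geq1$. On $\R\times Y$ consider the perturbed anti-self-duality equation:
\begin{equation}\label{eq:cont}
 \tfrac{d}{dt}B=-\grad\big(\CS+f_0+\chi_T(t)(f-f_0)\big)(B),
\end{equation}
with limits at both ends which are critical points of $\CS+f_0$. Differentiating the functional along a solution gives:
\begin{equation}\label{eq:energy}
 \int_\R\big\|\tfrac{d}{dt}B\big\|_{L^2}^2\,dt\leq E+2\sup|f-f_0|,
\end{equation}
where $E$ is the drop of $\CS+f_0$ between the two limits along the path $B$. For fixed limits, $E$ is an increasing affine function of the index. So on solutions of index at most $0$, the right hand side of \eqref{eq:energy} has an upper bound independent of $T$. For $T\geq1$, the left hand side is at least $2T\epsilon^2$ by Lemma \ref{lem:gap}. Hence there is $T_0$ such that \eqref{eq:cont} has no solutions of index at most $0$ for $T=T_0$.

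Consider the moduli spaces of \eqref{eq:cont} parametrized by $T\in[0,T_0]$. All solutions are irreducible, because their limits are. As in the construction of chain homotopies in \cite{KM:YAFT}, we make these moduli spaces regular by adding a small generic perturbation, supported where $t\in[T+2,T+3]$ and vanishing at $T=0$. This changes \eqref{eq:energy} by a bounded amount, so we may assume that the conclusion about $T_0$ still holds.

The perturbation terms are bounded in $L^\infty$, so \eqref{eq:energy} gives Uhlenbeck compactness up to breaking. A bubble lowers the index by at least $4N$, and so it does not occur in parametrized moduli spaces of dimension at most one. Since $T$ ranges over a compact interval, breaking occurs only at the two ends of the cylinder, at critical points of $\CS+f_0$. In particular, no reducible connection appears in a limit.

At $T=0$ the solutions of index $0$ are the constant ones, and they define the identity map of $\mathfrak C$. At $T=T_0$ there are none. Counting the zero dimensional parametrized moduli spaces therefore gives a chain homotopy from the identity of $\mathfrak C$ to zero. Thus $\IN(Y,\gamma)=0$.
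\end{proof}

\section{Questions}\label{sec:questions}

Theorem \ref{thm:faithful} exhibits a large subgroup of the symplectic mapping class group of $\Nnd$, but gives no upper bound for that group.

\begin{question}
For $d$ coprime to $N$, is $\Gamma_{N,d}\to\pi_0\Symp(\Nnd)$ surjective?
\end{question}

Our proof of Theorem \ref{thm:singular} for general $G$ passes to a subgroup $\SU(n)$ which is the identity component of a centralizer. This argument does not cover every central element. An element of order four in the center of ${\rm Spin}(10)$ is one case that it leaves open.

\begin{question}
Does Theorem \ref{thm:singular} hold for every pair $(G,z)$?
\end{question}

Finally, for $g=2$ and $d$ coprime to $N$, the sets $\cL_c^u$ with $c$ non-separating and $u$ central are Lagrangian copies of $\SU(N)$. Theorem \ref{thm:intersect} only shows that certain pairs of them have a common point. In rank two, minimal intersection numbers are computed for some pairs in \cite{DS2}.

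\begin{question}
In genus two, how does the minimal number of transverse intersection points of $\psi(\cL_c^u)$ and $\cL_{c'}^{u'}$, over all Hamiltonian diffeomorphisms $\psi$, depend on the rank $N$?
\end{question}

\end{document}
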